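\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On fundamental classes of Quot schemes for Calabi--Yau threefolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction.}

Let $X$ be a smooth complex projective threefold with trivial canonical bundle, and let $E$ be a vector bundle of rank $r$ on $X$. Write $\Quot(E,n)$ for the scheme of quotients $E\to A$ of length $n$. For $E=\Oo_X$ this is the Hilbert scheme of $n$ points. The quotients supported at $n$ distinct points are dense in a component of dimension $(r+2)n$, the \emph{principal component}. A bundle $V$ on $X$ gives a tautological bundle $V^{[n]}$ with fibre $H^0(A\otimes V)$.

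On a surface the Quot scheme is irreducible, by the theorem of Baranovsky \cite{Ba} and Ellingsrud--Lehn \cite{EL}, and Lehn \cite{Le} showed how to compute tautological integrals on the Hilbert scheme. On a threefold there are, for large $n$, components of dimension greater than $(r+2)n$ \cite{Ia}. The virtual class of Donaldson--Thomas theory has dimension zero \cite{Ri}, so it does not see the Chern classes of $V^{[n]}$. We show that there is nevertheless a canonical class of the full dimension $(r+2)n$, and we compute all tautological integrals over it.

To state the formula, let $\Phi$ be a polynomial in the Chern classes of finitely many tautological bundles. A subscript $i$ denotes pullback from the $i$-th factor of $X^n$, and $\Delta_{ij}\in H^6(X^n)$ is the class of a diagonal. All (co)homology is rational. Define $\Phi(z)\in H^*(X^n)[z_1,\dots,z_n]$ by replacing the Chern roots of each $V^{[n]}$ with the $z_i+v_i$, where $1\le i\le n$ and $v$ runs over the Chern roots of $V$. Put
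\[
e(z)=\sum_k(-1)^kc_k(E)z^{r-k},\qquad P(z)=z^3+c_2(X)z+c_3(X).
\]
For a directed graph $\Gamma$ on $\{1,\dots,n\}$ without multiple edges or directed cycles, let $p(\Gamma)$ be the proportion of the $n!$ orderings of the vertices in which every edge points forward. Set
\begin{equation}\label{eta}
\eta(\Phi)=\sum_\Gamma p(\Gamma)^2\,\Res\ \frac{\Phi(z)}{\prod_i e(z_i)_i}\ \prod_{(i\to j)\in\Gamma}\frac{-2\Delta_{ij}}{P(z_j-z_i)_i}\ \in H^*(X^n).
\end{equation}
Here $1/e(z_i)$ is expanded in powers of $z_i^{-1}$, the factor of an edge $i\to j$ is expanded in powers of $z_j^{-1}$, and $\Res$ is the coefficient of $(z_1\cdots z_n)^{-1}$.

\medskip
\noindent\textbf{Main Theorem.} \emph{For all $r$ and $n$ there is a canonical class}
\[
[\Quot(E,n)]^{\can}\in H_{2(r+2)n}(\Quot(E,n))
\]
\emph{with the following properties.}

(i) \emph{It differs from the fundamental class of the principal component by a class supported on the other components of dimension at least $(r+2)n$.}

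(ii) \emph{It extends to every holomorphic family of pairs $(X,E)$ with a fibrewise volume form, compatibly with base change.}

(iii) \emph{For every $\Phi$,}
\[
\int_{[\Quot(E,n)]^{\can}}\Phi\ =\ \frac1{n!}\int_{X^n}\eta(\Phi).
\]

\medskip
The construction starts from the irreducibility of the variety of commuting \emph{pairs} of matrices. This forces the lowest vanishing cohomology of the stack of zero-dimensional sheaves on $X$ to have rank one, locally over $\Sym^nX$. Our class is the square of a generator under Verdier duality. In Section 4 we deduce from (iii) a duality exchanging $E$ and $V$, and show that on an abelian threefold the integrals are governed by the dispersionless Toda equation.

\medskip
\noindent\textbf{Remark.} By (i), the formula computes the ordinary integrals over the principal component whenever all other components have smaller dimension. This is so for $n\le10$ and all $r$ \cite{Si}, and for $n\le 11$ and $r=1$ \cite{DJNT}. For $r=1$ the first known failure is at $n=78$ \cite{Ia}. We do not determine the contribution of the large components when they exist, and the method does not apply if $K_X$ is nontrivial.

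\medskip
\noindent\textbf{Remark.} Integrals over the principal component of a Hilbert scheme are universal polynomials in Chern numbers, by a theorem of Rennemo \cite{Re} which builds on work of J.~Li. The closest formulas to ours are those of B\'erczi and Szenes \cite{BS}, \cite{Be}. They concern manifolds of any dimension, but involve equivariant classes of Borel orbit closures which are known only for small $n$. Formula \eqref{eta} has no unknown ingredients. Its analogue for surfaces, with $p(\Gamma)$ in place of $p(\Gamma)^2$, is obtained by iterating the Hecke correspondences of \cite{EL}, \cite{Le}.

Several of our tools are borrowed. The generator above is a divided power in the cohomological Hall algebra of \cite{KoS}, and Lemma 1.2 is a form of dimensional reduction \cite{Da}. The gluing in Section 2 follows \cite{Jo}, \cite{BBDJS}; see \cite{RS} for the critical structure of Quot schemes. Lemma 3.2 adapts the restriction method for Thom polynomials \cite{Rim}.

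\section{Commuting triples.}

Put $G=GL_n$, $\g=\mathfrak{gl}_n$, $W=\g^3$ and $N=n^2-n$. The critical scheme of
\[
f(X_1,X_2,X_3)=\tr X_1[X_2,X_3]
\]
is the scheme $C\subset W$ of commuting triples. Let $\rho:C\to\Sym^n\C^3$ be the joint spectrum. The triples with $n$ distinct joint eigenvalues form a smooth connected open subset $C^\circ\subset C$, of codimension $2N$ in $W$.

The complex of vanishing cycles is
\[
\varphi=(R\Gamma_{\{\re f\ge0\}}\Q_W)|_{f^{-1}(0)}
\]
(cf.\ \cite[\S8.6]{KS}). Its support is $C$, and $\varphi[3n^2]$ is perverse. The vanishing cycle functor commutes naturally with Verdier duality, which gives a pairing
\begin{equation}\label{pair}
\varphi\otimes\varphi\longrightarrow\omega_C[-6n^2]=R\Gamma_C\Q_W .
\end{equation}
We denote the induced product by $\alpha\cdot\beta$. Everything is equivariant for $G$ and for the diagonal torus $H\subset SL_3$. Write $z_1,\dots,z_n$ and $t_1,t_2,t_3$ for the standard weights of these groups. In this section $P(z)=\prod_a(z+t_a)$.

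Let $\widetilde Y$ be the variety of triples together with an invariant complete flag. It is a vector bundle over the flag variety, of dimension $3n^2-N$. Let $\pi:\widetilde Y\to W$ be the projection and $Y$ its image. Then $C\subset Y\subset f^{-1}(0)$, so there are natural maps $R\Gamma_Y\Q_W\to\varphi\to\Q_Y$. Put
\[
y=\frac1{n!}\,\pi_*[\widetilde Y]\in H^{2N}_{G\times H}(W,W\setminus Y).
\]
Let $\gamma$ be its image in $H^{2N}_{G\times H}(C,\varphi)$ and $\bar\gamma$ its image in $H^{2N}_{G\times H}(W)$. Localization on the flag variety gives
\begin{equation}\label{gbar}
\bar\gamma=\frac1{n!}\sum_{w\in S_n}\ \prod_{i<j}\frac{P(z_{w(i)}-z_{w(j)})}{z_{w(i)}-z_{w(j)}} .
\end{equation}
Up to sign this is the equivariant class of the variety of commuting pairs (cf.\ \cite{GZ}).

\begin{lemma}
After the pairing \eqref{pair} is multiplied by a nonzero constant,

\textup{(i)} the image of $\gamma\cdot\gamma$ in the cohomology with supports in $Y$ is $y\cup\bar\gamma$;

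\textup{(ii)} the restriction of $\gamma\cdot\gamma$ to $C^\circ$ is the fundamental class.
\end{lemma}

\begin{proof}
The vanishing cycle functor is the identity on complexes supported on $f^{-1}(0)$. Its duality isomorphism for $\Q_Y$ is therefore an automorphism of $\omega_Y$. This is a nonzero scalar because $Y$ is connected, and we rescale so that it is $1$. Now apply naturality to $\Q_W\to\Q_Y$. It says that $R\Gamma_Y\Q_W\to\varphi$ is the transpose of $\varphi\to\Q_Y$. The latter map sends $\gamma$ to $\bar\gamma|_Y$, and (i) follows.

For degree reasons $\gamma\cdot\gamma$ restricts to $c\,[C^\circ]$ with $c\in\Q$. Forget supports and restrict to a diagonal triple in $C^\circ$, equivariantly for the diagonal torus of $G$. The normal space of $C^\circ$ contains each root twice. By (i) and \eqref{gbar},
\[
c\prod_{i\ne j}(z_i-z_j)^2=\bar\gamma^2|_{t=0}=\prod_{i<j}(z_i-z_j)^4 ,
\]
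so $c=1$.
\end{proof}

We use the rescaled pairing from now on.

\begin{lemma}
Let $\mathcal H^k$ be the sheaf on $\Sym^n\C^3$ associated with the presheaf $U\mapsto H^k_G(\rho^{-1}U,\varphi)$. Then $\mathcal H^k=0$ for $k<2N$, and $\mathcal H^{2N}$ is the constant sheaf of rank one generated by $\gamma$.
\end{lemma}

\begin{proof}
We compute the stalk at a cycle $\sum n_ip_i$. The group $SL_3$ and the maps $X_3\mapsto X_3-q(X_1)$, for polynomials $q$, preserve $f$ and commute with $G$. So we may assume that all $p_i$ lie in the plane $x_3=0$. Choose small disjoint balls $D_i$ around them in this plane. Let $U$ consist of the cycles with $n_i$ points in $D_i\times\{|x_3|<\varepsilon\}$. Let $C_2\subset\g^2$ be the variety of commuting pairs, and let $\Omega\subset C_2$ be the open set of pairs with $n_i$ joint eigenvalues in $D_i$.

Both $\varphi$ and $R\Gamma_{\{\re f\ge0\}}\Q_W$ are conic for the scaling of $X_3$ by positive reals. Moreover, the matrices of spectral radius less than $\varepsilon$ form a star-shaped neighbourhood of zero. Hence, by \cite[\S3.7]{KS},
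\[
H^k_G(\rho^{-1}U,\varphi)=H^k_G(\Omega,\varphi|_{X_3=0}),\qquad
\varphi|_{X_3=0}=R\,\mathrm{pr}_*R\Gamma_{\{\re f\ge0\}}\Q_W ,
\]
where $\mathrm{pr}:W\to\g^2$ forgets $X_3$. The set $\{\re f<0\}$ is a bundle of open half-spaces over $\g^2\setminus C_2$. Therefore $\varphi|_{X_3=0}=R\Gamma_{C_2}\Q_{\g^2}$.

By the theorem of Motzkin and Taussky \cite{MT}, $C_2$ is irreducible of codimension $N$. The pairs in $\Omega$ with distinct joint eigenvalues thus form a dense subset. This subset is smooth and connected, so $\Omega$ is irreducible too. It follows that the group above vanishes for $k<2N$ and has dimension one for $k=2N$. Finally, $\gamma$ is nonzero on every $\rho^{-1}U$ by Lemma 1.1(ii).
\end{proof}

\section{The canonical class.}

We work in the analytic category. A \emph{family} is a holomorphic submersion $\X\to B$ of complex manifolds with three-dimensional fibres, together with a fibrewise holomorphic volume form $\nu$. The fibres need not be compact or connected. A \emph{chart} is an open embedding over $B$ of an open subset of $\X$ into $B\times\C^3$ which takes $\nu$ to $dx_1\wedge dx_2\wedge dx_3$. Every finite subset of a fibre lies in a chart.

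Let $\Cc$ be the space of length $n$ sheaves on fibres of $\X$, equipped with a basis of their space of sections. It has a $G$-action and a map $\rho:\Cc\to S=\Sym^n(\X/B)$. A chart identifies the preimage of an open subset of $S$ with an open subset of $B\times C$. On this preimage we have the pullbacks of $\varphi$, $\gamma$ and the pairing. The next two lemmas will allow us to glue them.

\begin{lemma}
Let $f,f'$ be functions on germs of manifolds $M,M'$ of the same dimension, with critical schemes $K,K'$. Let $I$ be the ideal of $B\times K$ in $B\times M$, where $B$ is also a germ. Suppose that a map $\Psi:B\times M\to B\times M'$ over $B$ restricts to an isomorphism $\psi:B\times K\to B\times K'$, and that $f'\circ\Psi-f\in I^2$. Then $\psi$ extends to an isomorphism $B\times M\to B\times M'$ over $B$ which pulls $f'$ back to $f$.
\end{lemma}

\begin{proof}
Adding elements of $I$ to the coordinates of $\Psi$ does not affect the hypotheses. Since $\psi$ is an isomorphism on Zariski tangent spaces, we may arrange in this way that $\Psi$ is an isomorphism.

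Put $f_\tau=f+\tau(f'\circ\Psi-f)$. The partial derivatives of $f_\tau$ along $M$ lie in $I$. They generate $I$ exactly when they span $I/\mathfrak mI$. This is a Zariski open condition on $\tau\in\C$, and it holds at $0$ and $1$. Near such a value of $\tau$ we can write $\partial_\tau f_\tau=-v_\tau(f_\tau)$, where $v_\tau$ is a vector field along $M$ with coefficients in $I$. Its flow is the identity on $B\times K$ and identifies the nearby functions $f_\tau$. Compose finitely many such flows along a path from $0$ to $1$.
\end{proof}

\begin{lemma}
The isomorphism between open subsets of $B\times C$ induced by a change of chart satisfies the hypotheses of Lemma \textup{2.1} at every point.
\end{lemma}

\begin{proof}
Fix a point of $B\times C$ in the first chart, and let $(\Oo,\mathfrak m)$ be the local ring of $B\times W$ there. A function $u$ on $\X$, defined near the support of the corresponding sheaf, acts on the universal sheaf by a matrix over $\Oo/I$. Lift it to a matrix $\tilde u$ over $\Oo$ and put
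\[
s(u,v,w)=\tr\tilde u[\tilde v,\tilde w]\in\Oo/I^2 .
\]
Commutators of lifts have entries in $I$, so this does not depend on the lifts. We have to show that $s(x_1,x_2,x_3)=s(y_1,y_2,y_3)$ whenever $dx_1\wedge dx_2\wedge dx_3=dy_1\wedge dy_2\wedge dy_3=\nu$. Here and below, differentials are relative to $B$.

The map $s$ is alternating and $\Oo_B$-trilinear, and
\[
s(uv,h,w)+s(vh,u,w)+s(hu,v,w)=0 .
\]
So for fixed $w$ it is a cyclic $1$-cocycle. Modulo $\mathfrak m^k$ it factors through an Artin quotient $R$ of $\Oo_\X$. Hence it factors through $HC_1(R/\Oo_B)=\Omega^1_{R/\Oo_B}/dR$, by $(u,v)\mapsto u\,dv$ (see \cite[\S2.1]{Lo}). Since $k$ is arbitrary, $\sum s(u_i,v_i,w)=0$ whenever $\sum u_i\,dv_i$ is exact.

Suppose first that $x_3=y_3$. The form $y_1dy_2-x_1dx_2$ is closed on the level surfaces of $x_3$, so near the support it equals $dh+g\,dx_3$. The two values of $s$ then differ by $s(g,x_3,x_3)=0$. In general choose $w$ such that $dw\wedge dx_3$ and $dw\wedge dy_3$ vanish at no point of the support. Then choose $u,u'$ with $du\wedge dw\wedge dx_3=du'\wedge dw\wedge dy_3=\nu$. By the first case and cyclic symmetry,
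\[
s(x_1,x_2,x_3)=s(u,w,x_3)=s(u',w,y_3)=s(y_1,y_2,y_3).\qedhere
\]
\end{proof}

We now use the following result of Brav, Bussi, Dupont, Joyce and Szendr\H oi \cite[Theorem 3.1]{BBDJS}, in its local analytic form:

\smallskip
\emph{An automorphism of a germ of a manifold which preserves a function, and is the identity on its critical scheme, acts on the complex of vanishing cycles by $\pm1$.}
\smallskip

Thus on the overlap of two charts the two copies of $\varphi$ are locally identified, canonically up to sign. These identifications preserve the pairing. Indeed, the pairing amounts to an isomorphism of shifted perverse sheaves pulled back from $C$, so it can be compared on each fibre over $B$. There the identification comes from a local automorphism of $W$ preserving $f$.

The choices of sign form a double cover of the overlap. A point $(b,\sum n_ip_i)$ of $S$ has small neighbourhoods $U=B_0\times\prod\Sym^{n_i}D_i$, where $B_0$ and the $D_i$ are balls. Contracting the balls retracts $\rho^{-1}U$ onto $G/\prod GL_{n_i}$, which is connected and simply connected. So there are exactly two identifications over $\rho^{-1}U$. They are $G$-equivariant, as is any morphism between equivariant perverse sheaves for a connected group. By Lemma 1.2 each sends $\gamma$ to $c\gamma$ for some $c\in\Q$, and Lemma 1.1(ii) gives $c^2=1$. We choose the one with $c=1$. The cocycle condition follows from uniqueness.

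Perverse sheaves and their morphisms glue. We obtain an equivariant complex $\varphi$ on $\Cc$, with a pairing into $\omega_{\Cc/B}[-6n^2]$. By Lemma 1.2 and the Leray spectral sequence,
\[
H^{2N}_G(\Cc,\varphi)=H^0(S,\mathcal H^{2N}).
\]
So the local classes $\gamma$ come from a unique global class. Its square $\gamma\cdot\gamma$ is a relative Borel--Moore class on the stack $[\Cc/G]$, of complex dimension $2n$ over $B$.

Let $E$ be a bundle of rank $r$ on $\X$, and let $Q$ be the relative space of its length $n$ quotients. It is open in the vector bundle over $[\Cc/G]$ with fibre $\mathrm{Hom}(E,A)$, which has rank $rn$. We define
\[
[Q]^{\can}\in H^{-2(r+2)n}(Q,\omega_{Q/B})
\]
to be the smooth pullback of $\gamma\cdot\gamma$. All the isomorphisms used were defined over $B$. So the construction commutes with any holomorphic base change, and with passage to open subsets of $\X$.

\begin{lemma}
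If $\X=\X'\sqcup\X''$, then on each piece $Q'\times_BQ''$ of $Q$ the canonical class is the product of the canonical classes of the factors.
\end{lemma}

\begin{proof}
Let $n=n'+n''$ and $L=GL_{n'}\times GL_{n''}$. The corresponding piece of $\Cc$ is $G\times_L(\Cc'\times_B\Cc'')$. Work in a chart, and let $\Sigma\subset G$ be a small transversal to $L$ at $1$. The manifold $\Sigma\times W'\times W''\times\C^{4n'n''}$ has dimension $3n^2$. Consider on it the function $f'+f''+\sum u_k^2$, where the $u_k$ are the coordinates on the last factor. Lemma 2.1 applies to the map
\[
(g,X',X'',u)\mapsto g(X'\oplus X'')g^{-1}.
\]
Together with the Thom--Sebastiani theorem, it gives local isomorphisms
\[
\varphi|_{\Cc'\times_B\Cc''}\cong\varphi'\boxtimes\varphi''[-4n'n''].
\]
By the result quoted above they are well defined, and compatible with changes of chart, up to sign. They respect the pairings up to a constant \cite[\S2.4 and Appendix]{BBDJS}.

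As before, they exist over the whole preimage of a small open set of $S$. By Lemma 1.2 there is a unique scalar multiple which sends $\gamma$ to $\gamma'\boxtimes\gamma''$, and these multiples glue. The resulting isomorphism respects the pairings exactly, because on both sides the square restricts to the fundamental class where the points are distinct.
\end{proof}

\section{Proof of the Main Theorem.}

We prove a version of (iii) that makes sense in families. It is checked directly for families of vector spaces, and a topological argument then carries it over to $X$.

From now on a family comes with the bundle $E$ and the bundles $V$ occurring in $\Phi$. The map $\rho:Q\to S$ is proper, and $S$ is locally a product of $B$ with a rational homology manifold. So $\rho_*(\Phi\cap[Q]^{\can})$ is a cohomology class on $S$. Let $\xi(\Phi)$ be its pullback to the fibre power $\X^n_B$. Formula \eqref{eta}, with the relative tangent bundle, also defines a class $\eta(\Phi)$ on $\X^n_B$.

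Call a family \emph{linear} if $\X$ is the total space of a sum $T$ of three line bundles on $B$, the form $\nu$ comes from a trivialization of $\det T$, and the other bundles are pulled back from $B$.

\begin{lemma}
For a finite disjoint union of linear families over $B$ we have $\xi(\Phi)=\eta(\Phi)$.
\end{lemma}

\begin{proof}
The class $\Delta_{ij}$ vanishes where the $i$-th and $j$-th points lie in different members of the union, and $p(\Gamma)$ is multiplicative for disjoint unions of graphs. By Lemma 2.3 it is therefore enough to treat one linear family. Then $H^*(\X^n_B)=H^*(B)$ and $\Delta_{ij}=c_3(T)$.

The transition functions of $T$ lie in $H$, which acts on $W$ preserving $f$ and $\gamma$. So $\varphi$ and $\gamma$ are induced from the equivariant objects of Section 1. Let $\mathcal N$ be the space of $n$-dimensional vector spaces $M$ with maps $E_b\to M$ and $\mathbf X:T_b^*\otimes M\to M$, where $b\in B$, such that the image of $E_b$ generates $M$. The three operators are not required to commute. Then $\mathcal N$ is smooth over $B$ and contains $Q$, and $V^{[n]}$ extends to $\mathcal N$ as $V\otimes M$.

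Let $F\to\mathcal N$ parametrize in addition a chain of quotient modules $M=M_n\to\dots\to M_0=0$ with $\dim M_j=j$. The operators act on the line $\ell_j=\ker(M_j\to M_{j-1})$ through a point $p_j\in T_b$, which gives a map $F\to T^n_B$. By the Jordan--H\"older theorem, $\sum p_j$ extends $\rho$ continuously to the image of $F$ in $\mathcal N$. Lemma 1.1(i) now shows that $\xi(\Phi)$ is the direct image of $\Phi\,\bar\gamma$ under $F\to T_B^n$. Here the factor $1/n!$ in $y$ cancels the degree of $T_B^n\to S$.

The map $F\to T^n_B$ is a tower of projective bundles. Given $M_{j-1}$ and $p_j$, put
\[
K_j=\ker\big(E\oplus (T^*\otimes M_{j-1})\longrightarrow M_{j-1}\big),
\]
where the map is $\mathbf X-p_j$ on the second summand. The map is surjective, so $K_j$ is a vector bundle. Since $\mathbf X-p_j$ kills $\ell_j$, the map lifts to a surjection onto $M_j$, which exhibits $\ell_j$ as a quotient of $K_j$. Conversely, a one-dimensional quotient of $K_j$ defines by pushout a module $M_j$ generated by $E$.

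Put $z_j=c_1(\ell_j)$. The $z_j$ are the Chern roots of $M$, and the projective bundle formula gives
\[
\xi(\Phi)=\Res\ \frac{\Phi(z)\,\bar\gamma}{\prod_je(z_j)}\ \prod_{i<j}\frac{z_j-z_i}{P(z_j-z_i)} .
\]
Substitute \eqref{gbar}, viewed as an average over orderings. Take $i<j$ and put $u=z_j-z_i$. If $j$ precedes $i$ in the ordering, the pair contributes the factor $1$. Otherwise it contributes
\[
-\frac{P(-u)}{P(u)}=1-\frac{2c_3(T)}{P(u)},
\]
because $c_1(T)=0$. Let $R(\Gamma)$ be the residue attached to $\Gamma$ in \eqref{eta}. Expanding the product gives $\xi(\Phi)=\sum p(\Gamma)R(\Gamma)$, where the sum is over the graphs all of whose edges $i\to j$ have $i<j$. Relabelling the vertices changes neither $p(\Gamma)$ nor $R(\Gamma)\in H^*(B)$. Averaging over all relabellings produces the second factor $p(\Gamma)$ in \eqref{eta}.
\end{proof}

\begin{lemma}
Fix the ranks of the bundles. Suppose that to every family is assigned a class $\delta\in H^d(\X^n_B)$, compatibly with isomorphisms, base change and passage to open subsets of $\X$. If $\delta=0$ for disjoint unions of linear families, then $\delta=0$ for a projective threefold $X$ over a point.
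\end{lemma}

We postpone the proof of this lemma and first deduce the theorem.

\bigskip
\noindent\emph{Proof of the Main Theorem:}

Choose a volume form $\nu$ on $X$ and take the class constructed in Section 2. The family $X\times\C^*\to\C^*$ with form $\tau\nu$ shows that it does not depend on $\nu$. Property (ii) holds by construction.

Remove from $\Quot(E,n)$ the non-principal components of dimension at least $(r+2)n$. The Borel--Moore homology of what remains, in degree $2(r+2)n$, is spanned by the class of the principal component. By Lemma 1.1(ii) the canonical class restricts to this generator. The exact sequence of the pair gives (i).

By Lemmas 3.1 and 3.2, applied to $\delta=\xi(\Phi)-\eta(\Phi)$ in each degree, $\xi(\Phi)=\eta(\Phi)$ on $X^n$. Since $X^n\to\Sym^nX$ has degree $n!$, this gives (iii). \qed

\bigskip
\noindent\emph{Proof of Lemma 3.2:}

For a family with $n$ sections $s=(s_1,\dots,s_n)$, put $\delta(s)=s^*\delta\in H^d(B)$. This class depends only on a neighbourhood of the sections. For a family over $B\times\C$, it is the same on $B\times\{0\}$ and on $B\times\{1\}$.

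\medskip
\emph{Step 1. If any two of the sections are equal or disjoint, then $\delta(s)=0$.}

Replace $\X$ by disjoint neighbourhoods of the distinct sections, and deform each of them to its normal bundle, with parameter $\tau$. The form $\nu/\tau^3$ extends to a fibrewise volume form over $\tau=0$. The bundles are pulled back from $\X$, so over $\tau=0$ they come from $B$. Now pass to the space of splittings of the normal bundles into lines. This base change is injective on cohomology, and it yields a disjoint union of linear families.

\medskip
\emph{Step 2. A universal family on which $\delta$ vanishes.}

Let $G_0$ be the product of the general linear structure groups of our bundles. Fix $m\gg d$. Let $\mathrm{St}$ be a product of affine Stiefel varieties $\{(a,b):ba=1\}$, of connectivity much greater than $d$, on which $SL_m\times G_0$ acts freely. Put
\[
A=\mathrm{St}/(SL_m\times G_0)\ \times\ \C^l ,
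\]
with $l$ large. We may enlarge $\mathrm{St}$ and $l$ in Step 3. The smooth affine variety $A$ carries a $G_0$-bundle, and a bundle $U$ of rank $m$ with trivialized determinant. Since $U$ is a summand of a trivial bundle and $l$ is large, there is a bundle $J$ on $A$, with a trivial line summand, such that
\begin{equation}\label{stab}
J\oplus U\cong TA\oplus\Oo^{m-3}.
\end{equation}
Hence the transverse part of the zero locus of a section of $J$ is a threefold with a volume form and a $G_0$-bundle.

Choose a finite-dimensional space $R\subset H^0(A,J)$ which surjects onto $J/\mathfrak m_{a_1}^2\cdots\mathfrak m_{a_n}^2J$ for all $a_1,\dots,a_n\in A$. This is possible because these quotients have bounded length. We get a family
\[
\Z=\{(\sigma,a)\in R\times A:\ \sigma(a)=0,\ d_a\sigma\text{ is onto}\}\longrightarrow R .
\]
Stratify the manifold $\Z^n_R$ according to which of the $n$ points coincide. Let $Z\to A$ be the bundle of surjections $TA\to J$. A stratum with $k$ distinct points is an affine-space bundle over an open subset of $Z^k$, whose complement has codimension at least $\dim A$.

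Let $Z'\to A$ be the bundle of surjections $U\to\Oo^{m-3}$. Adding identity maps and using \eqref{stab}, we map both $Z$ and $Z'$ to the bundle of surjections $J\oplus U\to J\oplus\Oo^{m-3}$. These maps preserve kernels. On fibres they are, up to homotopy, stabilization maps $U(a)/U(3)\to U(b)/U(3)$ with $a\gg d$, so they are highly connected. Moreover $Z'$ is homotopy equivalent to $\mathrm{St}/(SL_3\times G_0)$. Consequently, in degrees at most $d$, the cohomology of the stratum is the polynomial ring $H^*(B(SL_3\times G_0)^k)$. The $SL_3$-bundles are the vertical tangent bundles $T_1,\dots,T_k$ at the $k$ points.

If the points have multiplicities $n_i$, the normal bundle of the stratum has Euler class $\prod c_3(T_i)^{n_i-1}$. Multiplication by this class is injective into degree $d$. Now add the strata one at a time, starting with the open one. If $\delta$ vanishes on the union of the earlier strata, then on the next union it is the Gysin image of a class $\alpha$ on the new stratum. Its restriction to that stratum is $\alpha$ times the Euler class, and is zero by Step 1. So $\alpha=0$. By induction $\delta=0$ on $\Z^n_R$.

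\medskip
\emph{Step 3. Comparison of $X$ with the universal family.}

By Jouanolou's construction there is an affine-space bundle $B\to X^n$ with $B$ affine. It gives $n$ sections $s$ of $X\times B\to B$, and it suffices to prove that $\delta(s)=0$. The union of the sections is finite over $B$, hence Stein. Every Stein subvariety has a Stein neighbourhood \cite{Siu}, so we may replace $X\times B$ by a Stein open subset $\X$.

Vector bundles on $\X$ are summands of trivial bundles, and $\X$ embeds properly in an affine space. So for large $\mathrm{St}$ and $l$ there is a closed embedding $\X\subset A\times B$ over $B$ which induces the given $G_0$-bundle, and under which $U$ restricts to $T_{\X/B}\oplus\Oo^{m-3}$. By \eqref{stab} the normal bundle of $\X$ is stably isomorphic to $J|_\X$. Their rank is large, so they are isomorphic topologically, and hence holomorphically by Grauert's theorem.

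By Cartan's Theorem B, any such isomorphism is the derivative of a section $\sigma$ of $J$ on $A\times B$ vanishing on $\X$. Near $\X$ the zero locus of $\sigma$ is $\X$. Since $J$ has a trivial line summand, we can adjust the determinant of the isomorphism so that the induced volume form is $\nu$.

Let $\mathcal I$ be the product of the squares of the ideals of the $n$ sections in $A\times B$. The sheaf $J/\mathcal IJ$ is finite over $B$. By the choice of $R$ and Nakayama's lemma, $R\otimes\Oo_B$ surjects onto its direct image. By Theorem B again there is a holomorphic map $\sigma':B\to R$ with $\sigma'\equiv\sigma$ modulo $\mathcal I$. The transverse zero loci of $(1-\tau)\sigma+\tau\sigma'$ form a family over $B\times\C$ which contains the $n$ sections. At $\tau=0$ it agrees with $\X$ near the sections. At $\tau=1$ it is pulled back from $\Z$. So $\delta(s)=0$ by Step 2. \qed

\section{Some consequences.}

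The first consequence is a threefold analogue of a symmetry found for curves by Oprea and Pandharipande \cite{OP}. For $r=1$ it converts Segre numbers of higher rank bundles on the Hilbert scheme into Segre numbers of line bundles on Quot schemes.

\begin{corollary}
If $E$ and $V$ have ranks $r,s\ge1$, then
\[
\int_{[\Quot(E,n)]^{\can}}\frac1{c(V^{[n]})}=(-1)^{(r+s)n}\int_{[\Quot(V,n)]^{\can}}\frac1{c(E^{[n]})}.
\]
\end{corollary}

\begin{proof}
On the left each vertex contributes $dz\big/\prod(z-\epsilon)\prod(1+z+v)$, where $\epsilon$ and $v$ run over the Chern roots of $E$ and $V$. This form is regular at infinity. Chern classes are nilpotent, so the term of a graph $\Gamma$ is a rational form on $(\mathbb P^1)^n$ with poles only along $z_i=0$, $z_i=-1$ and $z_i=z_j$. Its residue is the integral over $n$ nested circles separating $0$ from $-1$, in an order compatible with $\Gamma$.

The substitution $z\mapsto-1-z$ exchanges $E$ and $V$, with a sign $(-1)^{r+s}$ at each vertex. It reverses the order of the circles and turns the edge factors of $\Gamma$ into those of the opposite graph, which has the same weight $p(\Gamma)$.
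\end{proof}

Now let $\Phi$ be a multiplicative class of tautological bundles. Then $\Phi(z)=\prod_ig(z_i)_i$ for a series $g=\sum g_kz^k\in H^*(X)[[z]]$. Put $h=g/e$ and
\[
\mathsf F(q)=\log\sum_{n\ge0}q^n\int_{[\Quot(E,n)]^{\can}}\Phi .
\]
By the exponential formula, $\mathsf F$ is given by \eqref{eta} with the sum restricted to connected graphs. For such a graph, $\prod\Delta_{ij}$ is $c_3(X)^{b_1(\Gamma)}$ times the class of the small diagonal. So only trees and graphs with one cycle contribute.

On an abelian threefold only trees contribute. For $E=\Oo_X$ the series begins
\[
\mathsf F=\int_Xg_0\Big(q-\frac{q^2}2g_3+\frac{q^3}3\big(g_3^2+g_2g_4+2g_1g_5+4g_0g_6\big)-\cdots\Big).
\]
For a Laurent series $y$ in $z$, write $y_-$ for its polar part and $y_+=y-y_-$.

\begin{corollary}
Let $X$ be an abelian threefold. Define power series $y(z,a,b)$ and $u(z,a,b)$ in $q$ recursively by
\[
y=q\,h\,\exp(-\partial_z^2u),\qquad u=\int_0^a\!\!\int_0^by_-+\int_a^1\!\!\int_b^1y_+ .
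\]
Then $u$ solves the dispersionless Toda equation $\partial_a\partial_bu=q\,h\exp(-\partial_z^2u)$, and
\[
q\frac{d\mathsf F}{dq}=\int_X\int_0^1\!\!\int_0^1\Res_z\,y\ da\,db .
\]
\end{corollary}

\begin{proof}
The number $p(\Gamma)^2$ is the volume of the set of ways to place the vertices in the unit square so that both coordinates increase along every edge. Consider the exponential generating series of rooted trees with the root placed at $(a,b)$, in which all variables except those of the root have been integrated out. The operation $y\mapsto\Res_w2y(w)/(z-w)^3$ attached to an edge $w\to z$ gives $\partial_z^2y_-$. The operation attached to an edge $z\to w$ gives $\partial_z^2y_+$. Removing the root therefore shows that this series satisfies the recursion defining $y$. Forgetting the root counts each tree on $n$ vertices $n$ times, which gives the last formula.
\end{proof}

\bibliographystyle{amsplain}
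\begin{thebibliography}{BBDJS}

\bibitem[Ba]{Ba} V. Baranovsky, \emph{On punctual Quot schemes for algebraic surfaces}, arXiv preprint, 1997.

\bibitem[Be]{Be} G. B\'erczi, \emph{Tautological integrals on Hilbert scheme of points I}, arXiv:2303.14807.

\bibitem[BS]{BS} G. B\'erczi and A. Szenes, \emph{Multiple-point residue formulas for holomorphic maps}, arXiv:2112.15502.

\bibitem[BBDJS]{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce and B. Szendr\H oi, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, with an appendix by J. Sch\"urmann, J. Singul. \textbf{11} (2015).

\bibitem[Da]{Da} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. \textbf{68} (2017).

\bibitem[DJNT]{DJNT} T. Douvropoulos, J. Jelisiejew, B. I. U. N\o dland and Z. Teitler, \emph{The Hilbert scheme of 11 points in $\mathbb A^3$ is irreducible}, Combinatorial Algebraic Geometry, Springer, 2017.

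\bibitem[EL]{EL} G. Ellingsrud and M. Lehn, \emph{Irreducibility of the punctual quotient scheme of a surface}, Ark. Mat. \textbf{37} (1999).

\bibitem[GZ]{GZ} A. Garbali and P. Zinn-Justin, \emph{Shuffle algebras, lattice paths and the commuting scheme}, arXiv:2110.07155.

\bibitem[Ia]{Ia} A. Iarrobino, \emph{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. \textbf{285} (1984).

\bibitem[Jo]{Jo} D. Joyce, \emph{A classical model for derived critical loci}, J. Differential Geom. \textbf{101} (2015).

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

\bibitem[KoS]{KoS} M. Kontsevich and Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. \textbf{5} (2011).

\bibitem[Le]{Le} M. Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. \textbf{136} (1999).

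\bibitem[Lo]{Lo} J.-L. Loday, \emph{Cyclic Homology}, Springer, 1992.

\bibitem[MT]{MT} T. Motzkin and O. Taussky, \emph{Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. \textbf{80} (1955).

\bibitem[OP]{OP} D. Oprea and R. Pandharipande, \emph{Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics}, Geom. Topol. \textbf{25} (2021).

\bibitem[Re]{Re} J. V. Rennemo, \emph{Universal polynomials for tautological integrals on Hilbert schemes}, Geom. Topol. \textbf{21} (2017).

\bibitem[Ri]{Ri} A. T. Ricolfi, \emph{Virtual classes and virtual motives of Quot schemes on threefolds}, Adv. Math. \textbf{369} (2020).

\bibitem[RS]{RS} A. T. Ricolfi and M. Savvas, \emph{The d-critical structure on the Quot scheme of points of a Calabi--Yau 3-fold}, arXiv:2106.16133.

\bibitem[Rim]{Rim} R. Rim\'anyi, \emph{Thom polynomials, symmetries and incidences of singularities}, Invent. Math. \textbf{143} (2001).

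\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976).

\bibitem[\v Si]{Si} K. \v Sivic, \emph{On varieties of commuting triples III}, Linear Algebra Appl. \textbf{437} (2012).

\end{thebibliography}

\end{document}
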